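\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[noend]{algpseudocode}
\usepackage{enumitem}
\usepackage[a4paper, total={6.5in, 9in}]{geometry}

\DeclareMathOperator*{\E}{\mathbb{E}}
\let\Pr\relax
\DeclareMathOperator*{\Pr}{\mathbb{P}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\poly}{poly}
\newcommand{\stp}[1]{\emph{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Near-Optimal Edge-Coloring of Multigraphs\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that edge-colors any multigraph with $m$ edges and maximum degree $d$ in $O(m\log m)$ expected time, using at most $\max\{\chi',\, d+Cd^{1-c}\}$ colors.
Here $\chi'$ is the chromatic index and $c,C>0$ are absolute constants.
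The coloring is therefore asymptotically optimal for every multigraph, and it is \emph{exactly} optimal whenever $\chi'\geq d+Cd^{1-c}$.

Simple graphs can now be edge-colored within one color of optimal in near-linear time.
For multigraphs, the near-linear algorithms reach only the bounds of Vizing and Shannon, which can exceed $\chi'$ by a factor of $3/2$, and the known algorithms with a better ratio have running time bounds of at least $mn$ on $n$ vertices.
Our algorithm contracts the small dense sets that can force the chromatic index above $d$.
The contracted multigraph has colors to spare, so it can be colored by rounding a fractional edge-coloring.
The dense sets are colored exactly and then glued back in.
\end{abstract}

\section{Introduction}
\label{sec:intro}

To \emph{edge-color} a multigraph is to partition its edges into matchings, one for each color.
The least possible number of colors is the \emph{chromatic index} $\chi'$.
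Parallel edges are the normal case when the problem models scheduling, since two parties may need to meet many times.
This paper asks how close to $\chi'$ one can come in about the time needed to read the input.

Let $G$ have $n$ vertices, $m$ edges, maximum degree $d$, and at most $\mu$ edges between any two vertices.
Then $\chi'\geq d$, while $\chi'\leq d+\mu$ by Vizing's theorem~\cite{Viz64} and $\chi'\leq 3d/2$ by Shannon's theorem~\cite{Sha49}.
Computing $\chi'$ is NP-hard~\cite{Hol81}.

For simple graphs the question has a good answer.
Sinnamon~\cite{Sin19} found a $(d+1)$-edge-coloring in $O(m\sqrt n)$ time.
After several further improvements, Assadi, Behnezhad, Bhattacharya, Costa, Solomon, and Zhang obtained $O(m\log d)$ randomized time~\cite{ABB25} and $m^{1+o(1)}$ deterministic time~\cite{ABB26}.
Fast algorithms that use $(1+\varepsilon)d$ colors are also known~\cite{DHZ19,BD24}.

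For multigraphs the fast algorithms are much less accurate.
The algorithm \textproc{Greedy-Euler-Color} of~\cite{Sin19} uses $2d-1$ colors, and the methods of~\cite{ABB25} attain the bounds of Vizing and Shannon in near-linear time.
These bounds can both be as large as $3\chi'/2$.
The reason is that $\chi'$ depends on a second parameter.
A set $S$ of odd size contains at most $(|S|-1)/2$ edges of each color, so $\chi'$ is at least the \emph{density}
\[\Gamma=\max\left\{\frac{2e(S)}{|S|-1} \;:\; |S|\geq 3 \text{ is odd}\right\},\]
where $e(S)$ counts the edges inside $S$.

The accurate algorithms, in turn, are slow.
Those of Hochbaum, Nishizeki, and Shmoys~\cite{HNS86} and of Nishizeki and Kashiwagi~\cite{NK90} have asymptotic ratios $9/8$ and $11/10$ and take $O(m(n+d))$ time.
Sanders and Steurer~\cite{SS08} use $(1+\varepsilon)\chi'+O(1/\varepsilon)$ colors and $m(n+d)\poly(1/\varepsilon)$ time.
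Kahn~\cite{Kah96} proved that $\chi'$ is asymptotic to $\max\{d,\Gamma\}$, and the polynomial-time algorithms of Scheide~\cite{Sch10} and of Chen, Yu, and Zang~\cite{CYZ11} use $\max\{\lceil\Gamma\rceil,\, d+O(\sqrt d)\}$ colors.
The Goldberg--Seymour bound $\max\{\lceil\Gamma\rceil,\,d+1\}$ was established by Chen, Jing, and Zang~\cite{CJZ19}, and Chen, Hao, Yu, and Zang~\cite{CHYZ24} attain it in $O(n^5m^3)$ time.\footnote{For large multigraphs whose maximum degree is a suitable fraction of $\mu n$, Chen, Folz, and Shan~\cite{CFS26} have recently shown that $d$ and $\Gamma$ determine $\chi'$.}
To our knowledge, no near-linear algorithm was known to have an asymptotic ratio below $3/2$ on all multigraphs.

\subsection*{Contributions}

We bring the asymptotic ratio down to $1$.
Moreover, our coloring has no excess at all unless $\chi'$ is within a lower-order term of $d$.

\begin{itemize}
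\item
\textproc{Shrink-Color} edge-colors every multigraph with at most $\max\{\lceil\Gamma\rceil,\,d+Cd^{1-c}\}$ colors in $O(m\log m)$ expected time (Theorem~\ref{thm:main}).
No relation between $n$, $d$, and $\mu$ is assumed.
The bound on the number of colors holds on every run.
\item
\textproc{Near-Color}, its main subroutine, rounds a fractional edge-coloring with a relative loss that is polynomially small in the number of colors (Theorem~\ref{thm:near}).
All the work that depends polynomially on the accuracy is done on a small weighted graph, so it does not multiply $m$.
\end{itemize}

The result stops short of the Goldberg--Seymour bound, and we do not know whether that bound can be reached in near-linear time.
The constant $c$ is small and we have not optimized it.
For simple graphs the theorem adds nothing to~\cite{ABB25}.

Several ingredients come from earlier work.
Splitting a coloring problem at a dense odd set and rejoining the parts by permuting colors is a classical device; see Seymour~\cite{Sey79} and Plantholt~\cite{Pla99}.
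Our search for such sets localizes the uncrossing arguments of Gomory and Hu~\cite{GH61} and Padberg and Rao~\cite{PR82}.
The fractional coloring is found by multiplicative weights~\cite{PST95}.
The procedure \textproc{Merge} is a version of the swap rounding of Chekuri, Vondr\'ak, and Zenklusen~\cite{CVZ11}.
Kahn~\cite{Kah96} combined weakly correlated random matchings with the local lemma, and random splitting into subgraphs of low degree goes back to Karloff and Shmoys~\cite{KS87}.

Section~\ref{sec:strategy} describes the strategy, and Section~\ref{sec:main} proves the main theorem from the guarantees of three subroutines.
Sections~\ref{sec:find} and~\ref{sec:core} give the first two of them.
Sections~\ref{sec:tools} and~\ref{sec:list} prepare for the third, \textproc{Near-Color}, which appears in Section~\ref{sec:near}.

\section{Edge-coloring with Contraction}
\label{sec:strategy}

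\subsection{Preliminaries}
\label{sec:prelim}

Multigraphs have no loops.
The input $G=(V,E)$ is a list of $m$ edges, and we work on a RAM with words of $\Theta(\log m)$ bits.
We write $\mu(uv)$ for the number of edges joining the pair $uv$, and $\partial(S)$ for the number of edges leaving $S$.
A set $S$ of odd size is \emph{$t$-overfull} if $2e(S)>t(|S|-1)$.
A singleton is never overfull.
Thus $\Gamma$ is the least $t\geq 0$ for which no set is $t$-overfull, and $\Gamma\leq 3d/2$.
Put $\chi^*=\max\{d,\Gamma\}$.

For a family $\mathcal C$ of disjoint vertex sets, $G/\mathcal C$ is obtained by contracting each set to a vertex and discarding the edges inside it.
For one set $S$, the multigraph $G_S$ consists of the edges with an end in $S$, with all their ends outside $S$ replaced by one new vertex $r$.

We use the following known results.
\begin{enumerate}[label=(F\arabic*)]
\item\label{f:lp}
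We have $\chi^*\leq k$ if and only if there are nonnegative weights on matchings, of total at most $k$, that cover each pair $uv$ with weight at least $\mu(uv)$~\cite{Edm65}.
A cover of minimum total weight, using no more matchings than there are adjacent pairs, can be found in time $\poly(n,\log d)$ from the numbers $\mu(uv)$~\cite{GLS88}.
\item\label{f:pr}
For an integer $t\in[d,2d]$, a $t$-overfull set can be found or ruled out in time $\poly(n,\log d)$ from the numbers $\mu(uv)$, provided that no degree exceeds $t$~\cite{PR82}.
\item\label{f:sch}
An edge-coloring with at most $\max\{\lceil\Gamma\rceil,\,d+\sqrt d\}$ colors can be found in time $\poly(n,m)$~\cite{Sch10,SSTF12}.
\item\label{f:dp}
A matching with at least $1-\varepsilon$ times the maximum weight can be found in $O(m\varepsilon^{-1}\log\varepsilon^{-1})$ time~\cite{DP14}.
\item\label{f:viz}
A simple graph can be edge-colored with $d+1$ colors in $O(m\log m)$ expected time~\cite{ABB25}.\footnote{The time bound in~\cite{ABB25} holds with high probability. Checking the output and restarting turns it into a bound in expectation.}
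\item\label{f:greedy}
\textproc{Greedy-Euler-Color} edge-colors a multigraph with $2d-1$ colors in $O(m\log m)$ time~\cite{Sin19}.
\end{enumerate}

Fix a small constant $c>0$, to be chosen in Section~\ref{sec:main}.
Let $p$ be the power of two with $p\leq d^{c}<2p$, and put
\[s=\lceil d/p\rceil,\qquad \sigma=\lfloor d/p^2\rfloor.\]
If $d$ is below a constant, then~\ref{f:greedy} already proves our theorem for a suitable $C$.
We therefore assume throughout that $d$, and with it $p$, is sufficiently large.

\subsection{Strategy}

We aim for
\[k=\max\{\lceil\Gamma\rceil,\;d+2s\}\]
colors. Note that $k\leq 2d$.
Each vertex then has at least $2s$ more colors than it needs, so only dense odd sets can make the problem tight.
An approximation algorithm cannot be applied to these sets, since it may not waste a single color on them.
However, they have few vertices, and they can be separated from the rest of the multigraph.

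\begin{description}
\item[\emph{Shrink.}]
Choose a threshold $t$ slightly below $k$.
Find a family $\mathcal C$ of disjoint $t$-overfull sets, called \emph{cores}, such that $\chi^*(G/\mathcal C)\leq k-\sigma$.
\item[\emph{Approximate.}]
Edge-color $G/\mathcal C$, wasting at most $\sigma$ colors.
\item[\emph{Solve.}]
For each core $S$, edge-color $G_S$ with at most $k$ colors.
\item[\emph{Glue.}]
The edges leaving a core $S$ have distinct colors in $G/\mathcal C$, and they also have distinct colors in $G_S$.
Permute the colors of $G_S$ so that the two colorings agree on these edges.
\end{description}

Each core contains more than $d$ edges.
We can therefore spend $O(d)$ time on it, which pays for any fixed polynomial in $p$ when $c$ is small enough.

\subsection{Overfull Sets}

Define the \emph{deficit} of a vertex set by
\begin{equation}\label{eq:def}
f_t(S)=t|S|-2e(S)=\partial(S)+\sum_{v\in S}\bigl(t-\deg(v)\bigr).
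\end{equation}
A set of odd size is $t$-overfull exactly when $f_t(S)<t$.

\begin{lemma}\label{lem:small}
Let $d+s\leq t\leq 2d$, and let $G'$ be a multigraph with maximum degree at most $d$.
\begin{enumerate}[label=(\alph*)]
\item Every $t$-overfull set $S$ of $G'$ has $|S|<2p$ and $\partial(S)<t-3s$.
\item Let $\mathcal C$ be a family of disjoint $t$-overfull sets of $G'$. If $T$ is $t$-overfull in $G'/\mathcal C$, then the set $\hat T$ of vertices that it represents is $t$-overfull in $G'$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{eq:def}, $\partial(S)+s|S|<t\leq 2d$. Since $|S|\geq3$, this gives (a).
For (b), the size of $\hat T$ is odd.
Add the inequality $2e(S)>t(|S|-1)$ for each contracted set $S$ in $T$ to the corresponding inequality for $T$.
The result is $2e(\hat T)>t(|\hat T|-1)$.
\end{proof}

The next lemma shows that forcing the edges that leave a core to have distinct colors creates no new obstruction.

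\begin{lemma}\label{lem:piece}
Let $t\geq d+s$ and $k-3\sigma\leq t\leq k$, and let $S$ be $t$-overfull in $G$.
Then $G_S$ has at most $2p$ vertices, maximum degree at most $k-2s$, and density at most $k$.
\end{lemma}
\begin{proof}
The first two claims follow from Lemma~\ref{lem:small}(a), as $\deg(r)=\partial(S)$.
No subset of $S$ is $k$-overfull, because $k\geq\Gamma$.
It remains to consider $U\cup\{r\}$, where $U\subseteq S$ is nonempty and has even size.

Write $h(X)=\sum_{v\in X}(k-\deg(v))$ for $X\subseteq S$, and let $f_k$ and $\partial$ refer to $G$.
The edges of $G_S$ leaving $U\cup\{r\}$ are those leaving $S\setminus U$.
By~\eqref{eq:def}, the deficit of $U\cup\{r\}$ in $G_S$ is
\[\partial(S\setminus U)+h(U)+k-\partial(S)=k+f_k(S\setminus U)-f_k(S)+2h(U).\]
Here $f_k(S\setminus U)\geq k$, since $|S\setminus U|$ is odd.
Also $f_k(S)=f_t(S)+(k-t)|S|<k+6\sigma p\leq k+6s$, and $h(U)\geq 4s$.
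So the deficit is at least $k$.
\end{proof}

\section{Shrink-Color}
\label{sec:main}

We cannot afford to search for cores in $G$ itself.
Let the \emph{skeleton} $G_0$ consist of the pairs with $\mu(uv)\geq d/p^5$, with their multiplicities.
We store it as a weighted graph without isolated vertices.
It has at most $mp^5/d$ pairs, and each of its vertices has at most $p^5$ neighbors.

\textproc{Shrink-Color} calls three subroutines. The polynomials in their running times do not depend on $c$.
\begin{itemize}
\item
\textproc{Find-Cores}$(t)$ takes an integer $t\in[d+s,2d]$.
It returns a family $\mathcal C$ of disjoint $t$-overfull sets of $G_0$ such that $G_0/\mathcal C$ has no $t$-overfull set.
It takes $(m/d)\poly(p,\log d)$ time (Theorem~\ref{thm:find}).
\item
\textproc{Color-Core} edge-colors a multigraph satisfying the conclusion of Lemma~\ref{lem:piece} with at most $k$ colors, without being told $k$.
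Its time is linear in the number of edges, plus $O(d)+\poly(p,\log d)$ (Theorem~\ref{thm:core}).
\item
\textproc{Near-Color}$(H,\kappa,q)$ takes a multigraph $H$ with at most $m$ edges, an integer $\kappa$ with $\chi^*(H)\leq\kappa\leq 2m$, and a large power of two $q$ with $q^{52}\leq\kappa\leq e^{\sqrt q}$.
It edge-colors $H$ with at most $(1+107/q)\kappa$ colors in $O(m\log m)$ expected time (Theorem~\ref{thm:near}).
\end{itemize}

\textproc{Find-Cores}$(t)$ returns the empty family exactly when $t\geq\Gamma(G_0)$, so line~2 below can be carried out by binary search.

\begin{algorithmic}[1]
\Procedure{Shrink-Color}{$G$}
\Statex\textbf{\stp{Shrink}}
\State Let $t_0$ be the least integer in $[d+2s,2d]$ with $t_0\geq\Gamma(G_0)$
\State $\mathcal C\gets\textproc{Find-Cores}(t_0-2\sigma)$
\Statex\textbf{\stp{Approximate}}
\State $\textproc{Near-Color}(G/\mathcal C,\;t_0-\sigma,\;p^3)$
\Statex\textbf{\stp{Solve}}
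\For{$S\in\mathcal C$}
\State $\textproc{Color-Core}(G_S)$
\EndFor
\Statex\textbf{\stp{Glue}}
\For{$S\in\mathcal C$}
\State Permute the colors of $G_S$ to agree with $G/\mathcal C$ on the edges leaving $S$
\EndFor
\EndProcedure
\end{algorithmic}

We first check that little is lost by searching only the skeleton.

\begin{lemma}\label{lem:transfer}
If \textproc{Find-Cores}$(t)$ returns $\mathcal C$, then $\chi^*(G/\mathcal C)\leq t+\sigma$.
\end{lemma}
\begin{proof}
The sets in $\mathcal C$ are also $t$-overfull in $G$, so all degrees in $G/\mathcal C$ are at most $t$ by Lemma~\ref{lem:small}(a).
Suppose that $T$ is $(t+\sigma)$-overfull in $G/\mathcal C$.
By Lemma~\ref{lem:small}, it represents fewer than $2p$ vertices of $G$.
Among these, the skeleton omits at most $2p^2\cdot d/p^5\leq\sigma$ edges.
Hence in $G_0/\mathcal C$ we have
\[2e(T)>(t+\sigma)(|T|-1)-2\sigma\geq t(|T|-1),\]
contrary to the guarantee of \textproc{Find-Cores}.
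\end{proof}

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that every multigraph can be edge-colored with at most $\max\{\lceil\Gamma\rceil,\,d+Cd^{1-c}\}$ colors in $O(m\log m)$ expected time.
\end{theorem}
\begin{proof}
For large $d$ we show that \textproc{Shrink-Color} uses at most $k$ colors. This suffices because $2s=O(d^{1-c})$.

We have $t_0\leq k$, since $\Gamma(G_0)\leq\Gamma$.
Lemma~\ref{lem:transfer} with $t=t_0$ and $\mathcal C=\emptyset$ gives $\Gamma\leq t_0+\sigma$, and so $k\leq t_0+\sigma$.
Thus the threshold $t=t_0-2\sigma$ satisfies $k-3\sigma\leq t\leq k$, and $t\geq d+2s-2\sigma\geq d+s$.
By Lemma~\ref{lem:piece}, each call to \textproc{Color-Core} uses at most $k$ colors.

Let $\kappa=t_0-\sigma$, which lies between $d$ and $2d$.
Lemma~\ref{lem:transfer} gives $\chi^*(G/\mathcal C)\leq\kappa$.
If $c\leq1/156$ and $d$ is large, then $q=p^3$ satisfies $q^{52}\leq\kappa\leq e^{\sqrt q}$.
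So \textproc{Near-Color} uses at most $\kappa+214d/p^3\leq\kappa+\sigma\leq k$ colors.

Let $k'\leq k$ be the largest number of colors used by any of these calls, and take all permutations in the \stp{Glue} step on $\{1,\dots,k'\}$.
Afterwards the edges at a vertex of a core $S$ are colored as in $G_S$, and the edges at any other vertex are colored as in $G/\mathcal C$.
The result is an edge-coloring of $G$.

The multiplicities, the skeleton, and the contracted multigraphs can be built by sorting.
There are at most $m/d$ cores, and each edge appears in at most two of the multigraphs $G_S$.
Each permutation costs $O(d)$ time plus the number of edges recolored.
Including the $O(\log d)$ calls to \textproc{Find-Cores}, the expected time is $O(m\log m)+(m/d)\poly(p,\log d)$.
Choose $c\leq1/156$ so small that this polynomial is $O(d)$.
\end{proof}

Since $\chi'\geq\max\{d,\lceil\Gamma\rceil\}$, we obtain the following.

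\begin{corollary}
In $O(m\log m)$ expected time, every multigraph can be edge-colored with $\chi'+O((\chi')^{1-c})$ colors, and with exactly $\chi'$ colors if $\chi'\geq d+Cd^{1-c}$.
\end{corollary}

The remaining sections supply the three subroutines.

\section{Find-Cores}
\label{sec:find}

\textproc{Find-Cores} maintains a weighted graph $J=G_0/\mathcal C$, where $\mathcal C$ is initially empty.
It contracts $t$-overfull sets of $J$ until there are none.
By Lemma~\ref{lem:small}(b), every contracted vertex represents a $t$-overfull set of $G_0$.
By Lemma~\ref{lem:small}(a), every vertex of $J$ therefore has degree at most $t-s$ and has at most $2p^6$ neighbors.
The difficulty is to find the sets without repeated global computations.

Let $f=f_t$ be the deficit in $J$.
Join each vertex $v$ to a new sink by an edge of capacity $t-\deg(v)\geq s$, and use multiplicities as the capacities of the other edges.
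By~\eqref{eq:def}, $f(X)$ is the capacity of the cut around $X$. Counting edges gives
\begin{align}
f(X)+f(Y)&\geq f(X\cap Y)+f(X\cup Y),\label{eq:sub}\\
f(X)+f(Y)&\geq f(X\setminus Y)+f(Y\setminus X)+2s|X\cap Y|.\label{eq:posi}
\end{align}
Among the sets that contain $v$ and minimize $f$, there is a unique smallest one by~\eqref{eq:sub}. Call it $X_v$.
Say that $v$ is \emph{weak} if $f(X_v)<t$.
The \emph{regions} are the maximal sets among the $X_v$ with $v$ weak.
Each has fewer than $t/s\leq 2p$ vertices.

\begin{lemma}\label{lem:regions}
The regions are disjoint. For every $t$-overfull set $S$ of $J$, there is a region $X$ such that $S\cap X$ is $t$-overfull.
\end{lemma}
\begin{proof}
For every set $S$ we have $f(S\cup X_v)\geq f(X_v)$, so~\eqref{eq:sub} gives
\begin{equation}\label{eq:cap}
f(S\cap X_v)\leq f(S).
\end{equation}
If $u\in X_v$, then~\eqref{eq:cap} with $S=X_u$ shows that $X_u\subseteq X_v$.
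If $u\notin X_v$ and $v\notin X_u$, then $f(X_u\setminus X_v)\geq f(X_u)$ and $f(X_v\setminus X_u)\geq f(X_v)$, so~\eqref{eq:posi} shows that $X_u\cap X_v=\emptyset$.
Hence the regions are disjoint.

All vertices of a $t$-overfull set $S$ are weak, so the regions cover $S$.
Some region $X$ meets $S$ in an odd number of vertices, and $f(S\cap X)<t$ by~\eqref{eq:cap}.
\end{proof}

\begin{lemma}\label{lem:localflow}
Each set $X_v$ can be computed in $\poly(p)$ time.
\end{lemma}
\begin{proof}
Compute a maximum flow from $v$ to the sink by shortest augmenting paths.
Call a vertex \emph{saturated} if its edge to the sink is full.
No augmenting path leaves the sink, so a saturated vertex remains saturated.
The flow has value at most $f(\{v\})=t$, so at most $2p$ vertices are ever saturated.

A breadth-first search can stop when it discovers an unsaturated vertex.
It therefore scans the edges of saturated vertices only.
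The whole computation takes place on $v$, the vertices that are eventually saturated, their neighbors, and the sink.
This network has $O(p^7)$ vertices, and shortest augmenting paths solve it in $\poly(p)$ time.
At the end, $X_v$ is the set reachable from $v$ in the residual network.
\end{proof}

\begin{algorithmic}[1]
\Procedure{Find-Cores}{$t$}
\State $J\gets G_0$
\Repeat
\State Compute the regions of $J$
\For{each region $X$}
\While{$X$ has a $t$-overfull subset $S$}
\State Contract $S$, and keep the new vertex in $X$
\EndWhile
\EndFor
\Until{the round contracted nothing}
\State\Return the sets represented by the contracted vertices of $J$
\EndProcedure
\end{algorithmic}

\begin{theorem}\label{thm:find}
\textproc{Find-Cores}$(t)$ returns a family $\mathcal C$ of disjoint $t$-overfull sets of $G_0$ such that $G_0/\mathcal C$ has no $t$-overfull set. It takes $(m/d)\poly(p,\log d)$ time.
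\end{theorem}
\begin{proof}
By Lemma~\ref{lem:regions}, no overfull set is left when the procedure stops.
Whether a subset of a region is overfull depends only on the edges inside the region.
So by Lemma~\ref{lem:localflow} and~\ref{f:pr}, a round takes $\poly(p,\log d)$ time for each of the at most $2mp^5/d$ vertices of $J$.

After a round, every overfull set contains a vertex created in that round.
Otherwise it was overfull before the round, and Lemma~\ref{lem:regions} gives an overfull subset of a region that was never touched, contrary to line~6.
It follows that each set contracted in round $j+1$ contains a vertex created in round $j$ or $j+1$.
By induction, a vertex created in round $j$ represents at least $2j+1$ vertices of $G_0$.
By Lemma~\ref{lem:small}(a) there are at most $p$ rounds.
\end{proof}

\section{Color-Core}
\label{sec:core}

The multigraph $G_S$ has few vertices but too many edges for~\ref{f:sch}.
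We color most of its edges by rounding down a fractional coloring.
It is important to leave behind a small proportion of \emph{every} matching in that coloring, because this preserves a gap between the remaining degree and the remaining number of colors.

\begin{algorithmic}[1]
\Procedure{Color-Core}{$G_S$}
\State Find an optimal cover by matchings $M_1,\dots,M_j$ with weights $y_1,\dots,y_j$, using~\ref{f:lp}
\State $\theta\gets p^4/d$
\For{$i$ from $1$ to $j$}
\For{each of $\lfloor(1-\theta)y_i\rfloor$ new colors}
\State Give that color to one uncolored edge, if any, of each pair in $M_i$
\EndFor
\EndFor
\State Color the remaining edges with new colors, using~\ref{f:sch}
\EndProcedure
\end{algorithmic}

\begin{theorem}\label{thm:core}
If $G_S$ satisfies the conclusion of Lemma~\ref{lem:piece}, then \textproc{Color-Core} uses at most $k$ colors. It takes $O(|E(G_S)|+d)+\poly(p,\log d)$ time.
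\end{theorem}
\begin{proof}
We have $j\leq 2p^2$ and $\sum_i y_i\leq k$.
Let $G'$ consist of the edges left for line~7, and let
$k'=k-\sum_i\lfloor(1-\theta)y_i\rfloor$. Then $k'$ is an integer and $k'\geq\theta k$.

The weights $y_i-\lfloor(1-\theta)y_i\rfloor$ cover $G'$ and have total at most $k'$. Hence $\lceil\Gamma(G')\rceil\leq k'$.
A pair $uv$ keeps at most $\theta\mu(uv)$ edges, plus one for each $M_i$ containing it.
The maximum degree $d'$ of $G'$ thus satisfies
\[d'\leq\theta(k-2s)+j\leq\theta k-2p^3+2p^2.\]
As $\theta k\leq2p^4$, we get $\sqrt{d'}\leq2p^2$ and $d'+\sqrt{d'}\leq\theta k\leq k'$.
So line~7 uses at most $k'$ colors.
It takes $\poly(p)$ time because $G'$ has $O(p^5)$ edges.
Line~2 takes $\poly(p,\log d)$ time, and the loops can skip pairs that have no uncolored edges left.
\end{proof}

\section{Templates, Merges, and Resampling}
\label{sec:tools}

We now turn to \textproc{Near-Color}.
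It reserves colors for pairs of high multiplicity according to random matchings, and fits the other edges onto the vertices that these matchings leave free.
For this to work, different vertices must be free almost independently.
This section provides matchings with that property.

\subsection{Templates}

\begin{definition}
A \emph{template} in a simple graph is a pair $(M,A)$, where $M$ is a matching and $A$ is a set of vertices not covered by $M$.
The vertices in $A$ are \emph{free}.
For a list of templates, the \emph{frequency} $\phi(e)$ is the fraction of templates whose matching contains $e$, and $\pi_v$ is the fraction in which $v$ is free.
\end{definition}

\subsection{Merges}

Let $\lambda$ be a large integer. The following procedure combines two templates into one.

\begin{algorithmic}[1]
\Procedure{Merge}{$(M_1,A_1),(M_2,A_2),\lambda$}
\State Form the union of $M_1$ and $M_2$, keeping two copies of any common edge
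\State Delete each edge independently with probability $1/\lambda$
\State Delete all edges of every component with more than $\lambda^2$ vertices
\For{each component of what remains, including isolated vertices}
\State Choose $i\in\{1,2\}$ by a fair coin
\State Put its edges from $M_i$ into $M$, and its vertices from $A_i$ into $A$
\EndFor
\State\Return $(M,A)$
\EndProcedure
\end{algorithmic}

The output is a template.
The components of the union are paths and cycles, so an edge is deleted in line~4 only if a run of at least $(\lambda^2-1)/2$ edges on one side of it survives line~3.
This has probability at most $2(1-1/\lambda)^{(\lambda^2-1)/2}\leq1/\lambda$.
Thus each edge of the union enters $M$ with probability at least $(1-2/\lambda)/2$, and two copies of an edge never both enter.

To \emph{halve} a list is to group its templates in consecutive pairs and merge the pairs independently.
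The new frequencies satisfy
\begin{equation}\label{eq:freq}
\E[\phi'(e)]\geq(1-2/\lambda)\phi(e).
\end{equation}
To \emph{sample} from a list of length $2^j$ is to halve it $j$ times and return the one template left.

\begin{lemma}\label{lem:sample}
Let $(M,A)$ be sampled from a list of length $2^j$, and let $a_v$ be the indicator of $v\in A$.
\begin{enumerate}[label=(\alph*)]
\item $\Pr[e\in M]\geq(1-2j/\lambda)\phi(e)$ for every edge $e$.
\item $\E[a_u]=\pi_u$ and $\sum_{v\neq u}|\Cov(a_u,a_v)|\leq1$ for every vertex $u$.
\item For real weights $w_v$ and $y>0$,
\[\Pr\Bigl[\sum_v w_v(a_v-\pi_v)\geq y\Bigr]\leq\exp\Bigl(-\frac{y^2}{2\sum_v w_v^2}\Bigr).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from~\eqref{eq:freq}.
For the other parts, follow the fraction of the current templates in which $v$ is free. It starts at $\pi_v$ and ends at $a_v$.

Consider the halving of a list of length $T$, and condition on the earlier halvings and on the present deletions.
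Call $v$ \emph{undecided} in a merge if it lies in exactly one of $A_1$ and $A_2$.
Such a merge changes the fraction of $v$ by $\pm1/T$, according to the coin of its component. Other merges do not change it.
So the fractions are martingales, and $\E[a_v]=\pi_v$.

An undecided vertex has degree at most one in the union of $M_1$ and $M_2$.
Hence \emph{each component has at most two undecided vertices}.
In each of the $T/2$ merges, a coin that affects $u$ affects at most one other vertex.
The conditional covariances between the increment at $u$ and the increments at all other vertices therefore have total absolute value at most $1/(2T)$.
Increments from different halvings are uncorrelated, and summing over $T=2,4,8,\dots$ proves (b).

Similarly, the increment of the weighted sum is a linear combination of independent signs.
Each coefficient has the form $\pm w_u/T$ or $(\pm w_u\pm w_v)/T$, so the squares of the coefficients sum to at most $\sum_v w_v^2/T$.
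For any real $z$, the conditional moment generating function of the increment is thus at most $\exp(z^2\sum_v w_v^2/(2T))$.
The product of these bounds is at most $\exp(z^2\sum_v w_v^2/2)$, and Markov's inequality gives (c).
\end{proof}

Merging is a local operation.
Store the random choice for each edge at one of its ends, store a coin at each vertex, and let each component use the coin of its lowest-numbered vertex.
Because of line~4, the outcome of $j$ halvings at a vertex depends only on data within distance $O(j\lambda^2)$.

\subsection{Resampling}

Our failure probabilities will be small in terms of $d$ but not in terms of $n$, so we cannot take a union bound over all vertices.
We use the algorithm of Moser and Tardos~\cite{MT10} instead.
It applies to bad events determined by independent variables, and it repeatedly redraws the variables of an event that holds.
Suppose each event shares variables with at most $b$ others and has probability at most $x(1-x)^b$.
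Then each event is redrawn at most $x/(1-x)$ times in expectation before none holds.

\begin{lemma}\label{lem:resample}
Consider a procedure that uses independent random data stored at the vertices of a graph of maximum degree at most $\kappa$, where $\kappa\geq2$.
Suppose that its output at a vertex, which may declare the vertex \emph{bad}, depends only on data within distance $R\geq1$, and that drawing this data and computing this output take time $\kappa^{O(R)}$.
Suppose also that each vertex is bad with probability at most $\beta=\kappa^{-C_1R}$, for a sufficiently large constant $C_1$.
Then, after one run, an outcome with no bad vertex can be found in additional expected time linear in the number of vertices.
\end{lemma}
\begin{proof}
Take $b=\kappa^{2R+1}$ and $x=2\beta$.
Each event is redrawn at most $4\beta$ times in expectation.
After a redraw, we recompute the outputs within distance $2R$ and update the list of bad vertices.
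This takes time $\kappa^{O(R)}\leq1/\beta$.
\end{proof}

\section{Make-List}
\label{sec:list}

From now on, $H$ is a multigraph with at most $m$ edges and no isolated vertices, and $\chi^*(H)\leq\kappa\leq2m$.
The parameter $q$ is a power of two that exceeds a suitable absolute constant, and $q^{52}\leq\kappa\leq e^{\sqrt q}$.
Multiplicities and degrees refer to $H$.

Put $x_e=\mu(e)/\kappa$.
A pair $e$, and each edge joining it, is \emph{heavy} if $x_e\geq q^{-13}$ and \emph{light} otherwise.
The heavy pairs form a simple graph with $N\leq mq^{13}/\kappa$ edges, called the \emph{heavy graph}.
All templates will be in this graph.
Vertices outside it are regarded as free in every template and are not stored.

\textproc{Make-List} finds a short list whose frequencies approximate $x$.
Multiplicative weights yield a list whose length depends on $m$, and halving removes that dependence.
In the pseudocode, $n_e$ counts the matchings chosen so far that contain $e$.

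\begin{algorithmic}[1]
\Procedure{Make-List}{$H,\kappa,q$}
\State Let $T_0$ be the least power of two that is at least $q^{18}\ln m$
\For{$T_0$ iterations}
\State $w_e\gets\exp(-n_e/(q^{14}x_e))$ for every heavy pair $e$
\State Append a $(1-1/q)$-approximate maximum matching for the weights $w_e/x_e$
\EndFor
\While{the list has length $T>q^{18}$}
\State $\lambda\gets\lfloor(T/q^{13})^{1/5}\rfloor$
\State Halve the list, resampling until $\phi'(e)\geq(1-3/\lambda)\phi(e)$ for every $e$
\EndWhile
\State Delete each $e$ from as few matchings as possible so that $\phi(e)\leq(1-1/q)x_e$
\State In every template, declare all uncovered vertices free
\EndProcedure
\end{algorithmic}

\begin{lemma}\label{lem:list}
\textproc{Make-List} takes $O(m\log m)$ expected time and returns $q^{18}$ templates with $\phi(e)\geq(1-44/q)x_e$ for every heavy pair $e$.
If $\ell(v)$ is the number of light edges at $v$, then
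\begin{equation}\label{eq:pi}
\pi_v\geq\max\{1/q,\;\ell(v)/\kappa\}.
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $N\geq1$. Let $W=\sum_e w_e$, which is initially $N$.
By~\ref{f:lp}, some distribution on matchings contains each $e$ with probability at least $x_e$.
So the matching $M$ chosen in line~5 has $\sum_{e\in M}w_e/x_e\geq(1-1/q)W$.
Choosing $M$ multiplies $w_e$ by $\exp(-y_e)$ for $e\in M$, where $y_e=1/(q^{14}x_e)\leq1/q$.
Since $\exp(-y_e)\leq1-(1-1/q)y_e$, it multiplies $W$ by at most $1-(1-2/q)/q^{14}$.
At the end of the first loop, the inequality $w_e\leq W$ gives
\[\frac{n_e}{q^{14}x_e}\geq\frac{(1-2/q)T_0}{q^{14}}-\ln N,\qquad\text{and so}\qquad\phi(e)\geq(1-3/q)x_e.\]

In the second loop, $T=2^jq^{18}$ for some $j\geq1$, and $\lambda=\lfloor2^{j/5}q\rfloor$.
The relative losses $3/\lambda$ sum to at most $(6/q)\sum_{j\geq1}2^{-j/5}\leq41/q$.
Thus $\phi(e)\geq(1-44/q)x_e\geq q^{-13}/2$ throughout.

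We must justify line~8.
The number of merged matchings containing $e$ is a sum of independent indicators.
By~\eqref{eq:freq}, its mean is at least $(1-2/\lambda)\phi(e)T/2\geq\lambda^5/8$.
By Chernoff's bound, $e$ violates the condition with probability at most $\exp(-\lambda^3/16)$.
Call a vertex bad if some pair at it does so.
This depends on data within distance $R=O(\lambda^2)$ in the heavy graph, and it can be tested in time $T\kappa^{O(R)}=\kappa^{O(R)}$.
Since $\ln\kappa\leq\sqrt q\leq\sqrt\lambda$, Lemma~\ref{lem:resample} applies.

If line~9 changes $\phi(e)$, it leaves it at least $(1-1/q)x_e-q^{-18}\geq(1-2/q)x_e$.
Finally, if $v$ has $y\kappa$ heavy edges, then $\pi_v\geq1-(1-1/q)y$. As $y\leq1-\ell(v)/\kappa$, this proves~\eqref{eq:pi}.

By~\ref{f:dp}, the first loop takes $O(T_0Nq^2)=O((q^{33}/\kappa)\,m\log m)$ time; Appendix~\ref{app:numbers} deals with precision.
The list lengths in the second loop decrease geometrically, so it takes $O(T_0N)$ expected time.
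\end{proof}

\section{Near-Color}
\label{sec:near}

\textproc{Near-Color} draws $Q=q^{21}$ independent samples $(M_1,A_1),\dots,(M_Q,A_Q)$ from the list, with $\lambda=q^2$.
Let $L(v)=\{i: v\in A_i\}$.
Each sample receives $b=\lceil\kappa/q^{29}\rceil$ \emph{bins}, and each bin receives its own palette.
Put
\[B=bQ,\qquad D=\kappa/B,\]
so that there are $B$ bins and $q^8/2\leq D\leq q^8$.

In a bin of sample $i$, the heavy edges will join pairs of $M_i$ and the light edges will form a simple graph on $A_i$.
Edges that do not fit into a bin are \emph{set aside}.

\begin{algorithmic}[1]
\Procedure{Near-Color}{$H,\kappa,q$}
\State \textproc{Make-List}$(H,\kappa,q)$
\State Draw the samples $(M_i,A_i)$ for $i=1,\dots,Q$
\For{each heavy pair $e$}
\State Fill the bins of all samples with $e\in M_i$ with up to $\lceil D\rceil$ edges of $e$ each
\State Set aside the remaining edges of $e$
\EndFor
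\For{each light edge $uv$, in a fixed order and orientation}
\State Draw uniformly from $L(u)$ until an index $i\in L(v)$ appears, at most $q^2$ times
\State If one appears, choose a bin of sample $i$ uniformly at random
\If{a bin was chosen and it holds no edge joining $u$ and $v$}
\State Put the edge in that bin
\Else
\State Set the edge aside
\EndIf
\EndFor
\State Resample the choices of lines 3--13 until no vertex is bad
\State Edge-color each bin from its own palette of $\lceil(1+6/q)D\rceil+1$ colors
\State Edge-color the edges set aside by \textproc{Greedy-Euler-Color}, with new colors
\EndProcedure
\end{algorithmic}

If $L(u)$ is empty, line~8 makes no draws.
A vertex is \emph{bad} if it has more than $(1+6/q)D$ light edges in some bin, or if more than $50\kappa/q$ of its edges are set aside.

\subsection*{Analysis of the Samples}

Call a light edge $uv$ \emph{regular} if $|\Cov(a_u,a_v)|\leq q^{-3}$, in the notation of Lemma~\ref{lem:sample}.
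This notion is used only in the analysis.
By Lemma~\ref{lem:sample}(b), the irregular edges at a vertex lead to at most $q^3$ different neighbors.
Since they are light,
\begin{equation}\label{eq:irr}
\text{every vertex has at most $\kappa/q^{10}$ irregular edges.}
\end{equation}

\begin{lemma}\label{lem:typical}
Fix a vertex $u$. With probability $1-e^{-\Omega(q^6)}$, the samples are \emph{typical} at $u$, meaning that all of the following hold.
\begin{enumerate}[label=(\roman*)]
\item Every heavy pair $e$ at $u$ lies in at least $(1-46/q)x_eQ$ of the matchings $M_i$.
\item If $v$ is $u$ or a neighbor of $u$, then $(1-1/q)\pi_vQ\leq|L(v)|\leq(1+1/q)\pi_vQ$.
\item Every regular edge $uv$ has $|L(u)\cap L(v)|\geq(1-2/q)\pi_u\pi_vQ$.
\item For every $i$, summing over the light pairs $uv$ with $v\in A_i$,
\[\sum_v\frac{\mu(uv)}{\pi_v}\leq(1+1/q)\,\pi_u\kappa.\]
\end{enumerate}
\end{lemma}
\begin{proof}
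A sample takes $18\log_2q$ halvings.
By Lemmas~\ref{lem:sample}(a) and~\ref{lem:list}, $\Pr[e\in M_i]\geq(1-45/q)x_e$.
The count in (i) thus has mean at least $q^8/2$.
By Chernoff's bound it falls below $1-1/q$ times its mean with probability at most $e^{-q^6/4}$.

By~\eqref{eq:pi}, we have $\pi_v/q\geq q^{-3}$ and $\pi_u\pi_v/q\geq q^{-3}$.
In particular, both ends of a regular edge are free in a sample with probability at least $(1-1/q)\pi_u\pi_v$.
A violation of (ii) or (iii) therefore requires a sum of $Q$ independent indicators to deviate from its mean by $Q/q^3$.
By Hoeffding's inequality, this has probability at most $2e^{-2q^{15}}$.

For (iv), put $w_v=\mu(uv)/(\kappa\pi_v)$ if $uv$ is light, and $w_v=0$ otherwise.
By~\eqref{eq:pi}, $w_v\leq q^{-12}$ and $\sum_v w_v\leq q$, so $\sum_v w_v^2\leq q^{-11}$.
Also $\sum_v w_v\pi_v=\ell(u)/\kappa\leq\pi_u$.
Lemma~\ref{lem:sample}(c) with $y=q^{-2}\leq\pi_u/q$ bounds the probability of a violation for one $i$ by $e^{-q^7/2}$.

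There are $O(\kappa)$ conditions in all, and $\kappa\leq e^{\sqrt q}$, so a union bound completes the proof.
\end{proof}

\subsection*{Analysis of the Bins}

\begin{lemma}\label{lem:bad}
After lines 3--13, each vertex is bad with probability $e^{-\Omega(q^6)}$.
\end{lemma}
\begin{proof}
Fix a vertex $u$, and condition on samples that are typical at $u$.
The light edges now choose their bins independently.
An edge at $u$ makes at most $q^2$ draws from a set of size at least $Q/(2q)$, by (ii).
Hence
\begin{equation}\label{eq:anybin}
\text{a light edge at $u$ chooses any given bin with probability at most $2q^3/B$.}
\end{equation}

Consider a bin of sample $i$.
A light edge between $u$ and $v$ can choose it only if $v\in A_i$.
All indices in $L(u)\cap L(v)$ are equally likely.
So by (iii), a regular edge chooses the bin with probability at most $1/((1-2/q)\pi_u\pi_vB)$.
By (iv), \eqref{eq:irr}, and~\eqref{eq:anybin}, the expected number of edges at $u$ that choose the bin is at most
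\[\frac{1+1/q}{1-2/q}\cdot\frac{\kappa}{B}+\frac{\kappa}{q^{10}}\cdot\frac{2q^3}{B}\leq(1+5/q)D.\]
By Chernoff's bound, this number exceeds $(1+6/q)D$ with probability $e^{-\Omega(D/q^2)}=e^{-\Omega(q^6)}$.
We may take a union bound over the $B\leq\kappa$ bins.

Next we count the edges at $u$ that are set aside.
By (i), the bins have room for $(1-46/q)x_eQbD=(1-46/q)\mu(e)$ edges of each heavy pair $e$.
So at most $46\kappa/q$ heavy edges are set aside.

By (ii) and (iii), each draw of a regular edge succeeds with probability at least $1/(2q)$.
All $q^2$ draws fail with probability at most $e^{-q/2}$.
The earlier edges parallel to it occupy at most $\kappa/q^{13}$ bins.
By~\eqref{eq:anybin}, it chooses one of these with probability at most $2D/q^{10}\leq2/q^2$.
Thus, whatever the earlier edges have done, a regular edge is set aside with probability at most $2/q$.
The number set aside at $u$ is dominated by a binomial variable of mean $2\kappa/q$, and it exceeds $3\kappa/q$ with probability $e^{-\Omega(\kappa/q)}$.
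The irregular edges contribute at most $\kappa/q$ more, for a total of at most $50\kappa/q$.
\end{proof}

A single edge may make polynomially many draws in $q$.
The next lemma shows that the average edge makes only a constant number.

\begin{lemma}\label{lem:draws}
One run of lines 3--13 makes $O(m)$ draws in expectation.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:typical}, edges with an end at which the samples are not typical contribute $mq^2e^{-\Omega(q^6)}=O(m)$ draws in expectation.
We count the draws of the other edges.

Call $v$ \emph{busy} if $\pi_v<3/4$.
A busy vertex has more than $\kappa/4$ heavy edges, so there are at most $8m/\kappa$ busy vertices.
If neither end of $uv$ is busy, then $|L(u)\cap L(v)|\geq Q/3$ by (ii), and the edge makes at most three draws in expectation.
The irregular edges at a busy vertex make at most $q^2\cdot\kappa/q^{10}\leq\kappa$ draws altogether, which sums to $O(m)$.

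A regular edge $uv$ makes $O(1/\pi_u+1/\pi_v)$ draws in expectation, by (ii) and (iii).
The total is $O(\sum_v\ell(v)/\pi_v)$.
Vertices that are not busy contribute $O(m)$ to this sum.
Each busy vertex contributes at most $\kappa$, by~\eqref{eq:pi}.
\end{proof}

We can now prove the last guarantee used in Section~\ref{sec:main}.

\begin{theorem}\label{thm:near}
\textproc{Near-Color} edge-colors $H$ with at most $(1+107/q)\kappa$ colors in $O(m\log m)$ expected time.
\end{theorem}
\begin{proof}
The samples take $O(Nq^{18}Q)=O(mq^{52}/\kappa)=O(m)$ time to draw.
For each vertex of the heavy graph we store $L(v)$ both as an array and as a bit vector, so each draw in line~8 takes constant time.
Parallel edges in a bin and bad vertices are detected by sorting.
By Lemmas~\ref{lem:list} and~\ref{lem:draws}, lines 2--13 take $O(m\log m)$ expected time.

Store the random choices of each light edge at one of its ends.
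The outcome at $u$ is determined by the choices of the edges at $u$, and by the samples at $u$ and its neighbors.
It therefore depends on data within distance $R=O(q^4\log q)$ in $H$, and it can be computed from that data in time $\kappa^{O(R)}$.
Since $R\ln\kappa=O(q^{4.5}\log q)$, Lemmas~\ref{lem:resample} and~\ref{lem:bad} show that line~14 takes $O(m)$ expected time.

Now no vertex is bad.
In a bin of sample $i$, each pair of $M_i$ has at most $\lceil D\rceil$ edges and meets no other edge of the bin, so we give these edges distinct colors.
The light edges of the bin form a simple graph of maximum degree at most $(1+6/q)D$.
One application of~\ref{f:viz} to the disjoint union of these graphs colors them all.
By~\ref{f:greedy}, the edges set aside need at most $100\kappa/q$ colors.
Both steps take $O(m\log m)$ expected time.
Since $B\leq2\kappa/q^8$, the number of colors is at most
\[B\bigl((1+6/q)D+2\bigr)+\frac{100\kappa}{q}\leq(1+107/q)\kappa.\qedhere\]
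\end{proof}

\appendix
\section{Numbers and Randomness}
\label{app:numbers}

\paragraph*{The Weights in Make-List}
We keep each $w_e$ as a floating-point number of $O(\log m)$ bits.
An update multiplies it by a factor that is computed once for each pair, and so takes constant time.
With a large enough constant in the precision, the accumulated relative error is below $1/(8q)$.

Before calling~\ref{f:dp}, scale the weights $w_e/x_e$ so that the largest is $4qN$, and round them down to integers.
This changes the weight of a matching by at most $N$, which is at most a $1/(4q)$ fraction of the optimum.
Running~\ref{f:dp} with $\varepsilon=1/(4q)$ then gives the factor $1-1/q$ with respect to the exact weights.

\paragraph*{The Draws in Near-Color}
Lemma~\ref{lem:resample} requires independent variables, while the set $L(u)$ from which an edge draws depends on the samples.
We let the variable for a draw be a uniform real number $\xi\in[0,1)$.
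It selects position $\lfloor\xi\,|L(u)|\rfloor$ of the sorted array $L(u)$.
The digits of $\xi$ are generated a word at a time and only when needed, so a draw is exactly uniform and takes constant expected time.

\end{document}
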